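# Boundary rigidity from areas of minimal discs, without foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alexakis, Balehowsky and Nachman asked whether the least areas spanned by boundary curves determine a Riemannian 3-manifold. We answer this for discs in smooth manifolds bounded by a strictly mean convex sphere. Such a manifold is determined if and only if its uniquely minimizing discs cover a dense set, and in general the data determine the closure of that set. If the areas of all embedded minimal discs are used, then every strictly mean convex 3-ball without closed minimal surfaces is determined. No foliation, analyticity, smallness or knowledge of the boundary metric is assumed.

## 1. Introduction

All manifolds and metrics are smooth. Call $(M,g)$ *admissible* if it is a compact connected Riemannian 3-manifold whose boundary $S$ is a 2-sphere of positive mean curvature. A *curve* is a smooth simple closed curve in $S$. A *disc* is a smoothly embedded closed disc $\Sigma$, transverse to $S$, with $\Sigma\cap S=\partial\Sigma$. Curves and discs carry the $C^\infty$ topology. For a curve $\Gamma$ put

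$$a_g(\Gamma)=\inf\{\text{areas of Lipschitz maps of the disc into }M\text{ spanning }\Gamma\},$$

$$\mathcal A_g(\Gamma)=\{\operatorname{area}\Sigma:\ \Sigma\text{ a minimal disc},\ \partial\Sigma=\Gamma\}.$$

The problem is whether these data determine $(M,g)$. It is the two-dimensional analogue of boundary distance rigidity, and a model for bulk reconstruction in the AdS/CFT correspondence.

### Previous results

Alexakis, Balehowsky and Nachman [ABN] posed the least-area question. They conjectured a positive answer for balls foliated by area-minimizing surfaces. With the boundary metric given, they proved it for foliated $C^4$ metrics that are nearly Euclidean, thin or straight. Related arguments in physics appear in [BCFK].

Busch, Liimatainen, Salo and Tzou [BLST] treated conformal perturbations of analytic metrics. See also [FP] for an approach through foliated Plateau problems.

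The strongest general result I know is due to Cârstea, Lassas, Liimatainen and Tzou [CLLT]. They prove the conjecture of [ABN] in an exterior formulation, for manifolds foliated by minimal surfaces of any topology. They also prove rigidity of Einstein metrics under topological and non-trapping assumptions.

### New results

We need neither a foliation nor an equation for the metric. Throughout, $(M_1,g_1)$ and $(M_2,g_2)$ are admissible and have the same boundary $S$. Their topologies and boundary metrics are not assumed to agree.

Let $V(g)$ be the closure of the union of those discs that are the unique least-area disc for their boundary. Following the physics literature [F], call $M\setminus V(g)$ the *shadow*.

**Theorem A (least areas).**

1. *$V(g)$ contains a neighbourhood of $S$ and is the closure of its interior.*
2. *If $a_{g_1}=a_{g_2}$, there is a homeomorphism $V(g_1)\to V(g_2)$ that fixes $S$ pointwise and is a smooth Riemannian isometry between the interiors.*
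3. *If $g'\ge g$ on $M$ and $g'=g$ on $V(g)$, then $a_{g'}=a_g$.*

*Consequently, $a_g$ determines $(M,g)$ among admissible manifolds, up to an isometry fixing $S$, if and only if the shadow is empty.*

**Theorem B (all minimal discs).** *Suppose that $M_1$ is a ball containing no closed minimal surface. If $\mathcal A_{g_1}(\Gamma)\subset\mathcal A_{g_2}(\Gamma)$ for every curve $\Gamma$, then there is an isometry $M_1\to M_2$ fixing $S$ pointwise.*

The data in Theorem B are unlabelled sets of numbers. By the maximum principle, the theorem applies to every strictly mean convex ball with $\operatorname{Ric}\ge0$. It also applies to every such ball that carries a strictly convex function.

**Example.** Take $g=dr^2+\tanh^2(r)\,g_{S^2}$ on $\{r\le r_0\}$. This ball has positive curvature and strictly convex boundary, so Theorem B applies. Every least-area disc has area at most $4\pi$. By the monotonicity formula, a minimal disc meeting $\{r\le1\}$ has area at least $c\,r_0$ when $r_0$ is large. So for large $r_0$ there is a shadow. Least areas then fail to determine $g$, but $\mathcal A_g$ determines it.

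The method also gives the foliated case from data on $S$ alone.

**Corollary C.** *Let $\tau:M_1\to[0,1]$ be continuous, with $\tau^{-1}(0)$ and $\tau^{-1}(1)$ single points of $S$. Suppose that elsewhere $\tau$ is a smooth submersion whose level sets $\Sigma_t$ are minimal discs. If $a_{g_1}=a_{g_2}$ near each curve $\partial\Sigma_t$, then there is an isometry $M_1\to M_2$ fixing $S$ pointwise.*

### Method and credit

The starting point is the strategy of Lin and Lin [LL] for the weighted $p$-Laplacian, which extends a planar argument of [CF]. One linearizes at a nontrivial solution and obtains a diffeomorphism from an anisotropic Calderón theorem. One then removes this gauge, because the structure of the linearization forces a conformality condition that the boundary values make trivial.

Here there is one diffeomorphism for each curve. Its variation with the curve is governed by a holomorphic function that vanishes on the boundary. This gives an isometry near a single disc (Proposition 4). That local step has the same purpose as the construction of the isometry in [CLLT].

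The main new content is the passage to Theorems A and B. It requires crossing degenerate discs (Lemmas 3 and 6) and crossing sets that no regular minimizer meets (Lemma 5).

Several other ideas are borrowed:

- Reading the Jacobi Dirichlet-to-Neumann map from the second variation is from [ABN].
- Differentiating a family of gauges goes back to [SU].
- Embedding a manifold by solutions is from [LLS].
- Continuation in a space of germs is used in [LU].
- The parity argument goes back to [TT].

## 2. Preliminaries

### 2.1. Quoted results

A *Jacobi field* on a minimal disc $\Sigma$ with unit normal $\nu$ is a solution of

$$Jv:=\Delta_\Sigma v+\big(|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)\big)v=0.$$

Let $K(\Sigma)$ be the space of Jacobi fields vanishing on $\partial\Sigma$. The disc is *nondegenerate* if $K(\Sigma)=0$. A curve is *bumpy* if every minimal disc it bounds is nondegenerate.

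We use standard elliptic theory, the basic local theory of minimal surfaces [CM], and the following four results.

**(F1)** [MY, W2] In an admissible manifold, $a_g(\Gamma)$ is attained, and least-area discs are embedded minimal discs. The function $a_g$ is continuous. If $\Gamma_k\to\Gamma$, least-area discs for $\Gamma_k$ subconverge smoothly to a least-area disc for $\Gamma$.

**(F2)** [Sch] For each $\delta>0$, stable minimal discs have uniformly bounded second fundamental form at distance at least $\delta$ from $S$. Higher derivative bounds follow from elliptic estimates.

**(F3)** [W3; HW, Theorem 2.1 and §2] Let $M$ be an admissible ball with no closed minimal surface. Then minimal discs satisfy $\operatorname{area}\Sigma\le C\operatorname{length}\partial\Sigma$. Minimal discs whose boundaries converge smoothly to a curve subconverge smoothly to a minimal disc. Every bumpy curve bounds an odd number of minimal discs.

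**(F4)** [IUY]; in this form, [CLT, Theorem 1.1]. Let $\gamma_i$ be smooth metrics and $q_i$ smooth potentials on the closed disc $\mathbb D$, for $i=1,2$. Suppose the Dirichlet problems for $\Delta_{\gamma_i}+q_i$ are uniquely solvable and have the same Dirichlet-to-Neumann map. Then there are a diffeomorphism $\Phi$ fixing $\partial\mathbb D$ pointwise and a function $\lambda>0$ such that $\gamma_1=\lambda\Phi^*\gamma_2$ and $q_1=\lambda^{-1}\Phi^*q_2$.

In (F4), $\Phi^*$ takes solutions to solutions. It suffices that the density-valued maps $v|_{\partial\mathbb D}\mapsto\partial_\eta v\,dl$ agree, where $\eta$ is the outward conormal and $dl$ is arclength. Indeed, a conformal rescaling of $(\gamma_2,q_2)$ preserves this map and can make the two length elements equal.

### 2.2. Families of minimal discs

We recall the local structure theory of [W1]. Near a minimal disc $\Sigma$, use coordinates $\mathbb D\times(-1,1)$ in which $\Sigma=\mathbb D\times\{0\}$ and $S$ is $\partial\mathbb D\times(-1,1)$. Write $(s,t)$ for the coordinates on $S$. Nearby discs are graphs, and nearby curves have the form $\Gamma_f=\{t=f(s)\}$.

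Extend $J$ to a slightly larger disc on which its Dirichlet problem is uniquely solvable. This is possible by strict domain monotonicity of eigenvalues, and it shows that $J:C^{2,\alpha}(\mathbb D)\to C^\alpha(\mathbb D)$ has a bounded right inverse. So the minimal $C^{2,\alpha}$ graphs near $\Sigma$ form a Banach manifold, whose tangent spaces are the spaces of Jacobi fields.

On this manifold the boundary map $\Pi$, which sends a graph to its boundary value $f$, is smooth and Fredholm of index zero. The kernel of $d\Pi$ is $K(\Sigma)$. Its range is

$$\Big\{h:\ \int_{\partial\Sigma}\beta h\,\partial_\eta w\,dl=0\ \text{ for all }w\in K(\Sigma)\Big\},\qquad \beta=\langle\partial_t,\nu\rangle>0. \tag{1}$$

Choose a finite-dimensional complement $E\subset C^\infty(\partial\mathbb D)$ to this range. Near $\Sigma$, the map $\Pi$ is transverse to $f+E'$ for every smooth $f$ and every finite-dimensional $E'$ with $E\subset E'\subset C^\infty$. By elliptic regularity, $\Pi^{-1}(f+E')$ is a smooth family of smooth discs, of dimension $\dim E'$.

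If $\Sigma$ is nondegenerate, there is a unique nearby minimal disc $\Sigma(f)$ for each small $f$. We call $f\mapsto\operatorname{area}\Sigma(f)$ the *local area function* of $\Sigma$.

**Lemma 1.** *Bumpy curves are residual among all curves, and among the curves through any given $p\in S$.*

*Proof.* Being Fredholm, $\Pi$ is proper on a small closed neighbourhood of $\Sigma$, so its critical values there form a closed set. By Sard's theorem this set meets each $f+E$ in a null set. It is therefore nowhere dense in $C^\infty$. Countably many such neighbourhoods cover all smooth minimal discs.

For curves through $p=(s_0,0)$, use the same argument with $E$ consisting of functions that vanish at $s_0$. Such an $E$ exists because the conditions in (1) are given by smooth densities. ∎

**Lemma 2 (Runge property).** *Given distinct points $x_1,\dots,x_k\in\Sigma$, any 2-jets satisfying $Jv(x_l)=0$ are attained by a Jacobi field on $\Sigma$.*

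*Proof.* Work on the larger disc. Let $T$ be a distribution of order at most 2, supported at the $x_l$, that annihilates all solutions. Solve $Jw=T$ with zero boundary values. By Green's formula, the normal derivative of $w$ also vanishes on the boundary. By unique continuation, $w$ is supported at the $x_l$. Since $Jw$ has order at most 2, $w=\sum c_l\delta_{x_l}$. Thus the equations $Jv(x_l)=0$ are the only linear constraints on the jets. ∎

By Lemma 2 and compactness, every minimal disc belongs to a finite-dimensional smooth family of minimal discs $F:B\times\mathbb D\to M$ for which **$F$ is a submersion**. Indeed, take $E'$ so large that the corresponding Jacobi fields have no common zero.

Since discs are transverse to $S$, a defining function of $S$ pulls back to a defining function of $B\times\partial\mathbb D$. So $F$ is locally a coordinate projection, also at boundary points.

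### 2.3. Variation of area

Along $\Gamma_f$, let $n$ be the outward unit normal of $S$. Let $m$ be the unit normal to $\Gamma_f$ in $S$ with $\mu:=\langle\partial_t,m\rangle>0$. For a minimal graph with boundary $\Gamma_f$, write

$$\eta=\cos\theta\,m+\sin\theta\,n,\qquad \nu=\sin\theta\,m-\cos\theta\,n,\qquad 0<\theta<\pi.$$

Let $\rho\,ds\,dt$ be the area element of $S$, so that $\rho\,ds=\mu\,dl$. Put $P=\rho\cos\theta$. Then $\beta=\mu\sin\theta$, and so

$$\beta^2=\mu^2\,(1-P^2/\rho^2). \tag{2}$$

Consider a variation through minimal discs with boundary velocity $h\partial_t$. Write its velocity as $v\nu+W$ with $W$ tangential. Then $v$ is a Jacobi field with boundary value $\beta h$, and

$$\operatorname{area}'=\int Ph\,ds,\qquad \nu'=-\nabla v+\nabla_W\nu. \tag{3}$$

Differentiate $P=-\rho\langle\nu,n\rangle$. On the boundary, $W$ is $h$ times a fixed vector field, and $\langle\nabla v,n\rangle=\sin\theta\,\partial_\eta v$. Hence

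$$P'\,ds=\beta\,\partial_\eta v\,dl+\kappa h\,ds, \tag{4}$$

where $\kappa$ is a smooth function independent of the variation.

Let $\Lambda_0$ be the Fourier multiplier $e^{i\ell s}\mapsto|\ell|e^{i\ell s}$. By uniformization, the density-valued Dirichlet-to-Neumann map of $\Delta_\Sigma$ equals $\Lambda_0$ plus a smoothing operator. The difference between $v$ and the harmonic extension of $\beta h$ solves a Dirichlet problem with zero boundary data, and is two derivatives smoother than that extension. Thus, for nondegenerate $\Sigma$,

$$P'=\beta\Lambda_0(\beta h)+\kappa h+\mathcal Kh,\qquad \mathcal K\text{ compact on }L^2. \tag{5}$$

For degenerate $\Sigma$, (5) holds for $h$ in the range (1), provided that difference is chosen orthogonal to $K(\Sigma)$.

The quadratic form $Q(h)=\int P'h\,ds$ on the range does not depend on the choice of $v$, by (1) and (4). For a smooth function $\chi$, correct $\chi\cos(\ell s)$ by an element of $E$ to obtain a function $h_\ell$ in the range. The correction decays faster than any power of $\ell$. By (5),

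$$\lim_{\ell\to\infty}\ell^{-1}Q(h_\ell)=\tfrac12\int\beta^2\chi^2\,ds. \tag{6}$$

Sard's theorem does not exclude an open set of degenerate discs lying over a thin set of curves. The next lemma does.

**Lemma 3.** *Nondegenerate discs are dense among minimal discs.*

*Proof.* Suppose that a nonempty open set of minimal discs consists of degenerate ones. Choose $\Sigma$ in it with $d=\dim K(\Sigma)\ge1$ minimal. By upper semicontinuity, $\dim K=d$ for all nearby minimal discs. Hence each map $\Pi:\Pi^{-1}(E')\to E'$ has constant rank on these discs. Let $Z$ be a small connected neighbourhood of $\Sigma$ in $\Pi^{-1}(0)$. It is a $d$-manifold whose tangent spaces are the kernels $K$.

Fix $E'$. Near each point of $Z$, the map $\Pi$ is a submersion onto a submanifold of $E'$ through $0$. By (3), area is constant along the fibres, so it descends to a function on that submanifold. The germs at $0$ of the submanifold and of the function are locally constant along $Z$, hence constant.

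The tangent space of the submanifold at $0$ is $E'\cap\operatorname{range}d\Pi$. Since $E'$ is arbitrary, the space $\mathcal H$ of smooth functions in the range (1) is the same at all points of $Z$.

By (4), the derivative of $P$ along $Z$ is $w\mapsto\beta\,\partial_\eta w\,dl/ds$. It is injective by unique continuation, and by (1) its image is the fixed $d$-dimensional space $\mathcal H^\perp$. So $P(Z)$ is open in an affine space. We can therefore choose $\Sigma_-,\Sigma_0,\Sigma_+\in Z$ with

$$P_\pm=P_0\pm\psi,\qquad\psi\not\equiv0.$$

Given $h\in\mathcal H$, take $E'\ni h$ and a path $f(\sigma)$ in the image submanifold with $f(0)=0$ and $f'(0)=h$. Lift this path through each of the three discs. The three lifts have the same area for small $\sigma$. By (3), the second derivative of area at $\sigma=0$ is $Q(h)+\int Pf''(0)\,ds$. Since $P_++P_-=2P_0$, we get $Q_++Q_-=2Q_0$ on $\mathcal H$.

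Now (6) gives $\beta_+^2+\beta_-^2=2\beta_0^2$. The three discs have the same boundary, hence the same $\mu$ and $\rho$. By (2), $\psi=0$, a contradiction. ∎

### 2.4. Local isometries

Embed $M_i$ in a closed Riemannian 3-manifold $\widehat M_i$. Let $\mathcal J$ be the manifold of triples $\zeta=(x,y,L)$ with $L:T_x\widehat M_1\to T_y\widehat M_2$ linear. Let $\mathcal I\subset\mathcal J$ be the compact submanifold on which $L$ is an isometry. For a map $\Psi$ write $j\Psi(x)=(x,\Psi(x),d\Psi_x)$.

For $\xi\in T_x\widehat M_1$, define $\operatorname{hor}(\zeta,\xi)\in T_\zeta\mathcal J$ by letting $x$ move with velocity $\xi$, letting $y$ move with velocity $L\xi$, and keeping $L$ parallel. Every local isometry satisfies

$$d(j\Psi)(\xi)=\operatorname{hor}(j\Psi,\xi). \tag{7}$$

In particular, its germ at a point is determined by its 1-jet there.

A *matching* is a local isometry from a relatively open set $U\subset M_1$ into $M_2$ that is the identity on $U\cap S$. Its 1-jet at $p\in U\cap S$ must be the jet $\iota_p$ that is the identity on $T_pS$ and takes the unit normal $n_1$ to $n_2$. By an open-and-closed argument:

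**(U)** *Two matchings defined near a connected set that meets $S$ have the same germs along that set.*

A disc in $M_1$ is *matched* if some matching is defined on a neighbourhood of it.

## 3. Removing the gauge

**Proposition 4.** *Let $\Sigma_i\subset M_i$ be nondegenerate minimal discs with the same boundary and the same local area function. Then some matching maps a neighbourhood of $\Sigma_1$ diffeomorphically onto a neighbourhood of $\Sigma_2$, and maps $\Sigma_1$ onto $\Sigma_2$.*

*Proof.* Use the same coordinates $(s,t)$ on $S$ for both manifolds.

**Step 1: one conformal map for each curve.** By (3), $P_1=P_2$ for all small $f$. So the two operators (5) agree. By (6), $\beta_1=\beta_2$. Multiplication by $\kappa_1-\kappa_2$ is then compact on $L^2$, so $\kappa_1=\kappa_2$. By (4), the two Jacobi operators have the same density-valued Dirichlet-to-Neumann map.

Let $v^i_{f,h}$ be the Jacobi field on $\Sigma_i(f)$ with boundary value $\beta h$. By (F4) there is a conformal diffeomorphism $\Phi_f:\Sigma_1(f)\to\Sigma_2(f)$, fixing $\Gamma_f$ pointwise, such that

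$$v^2_{f,h}\circ\Phi_f=v^1_{f,h}\quad\text{for all }h. \tag{8}$$

By Lemma 2 and compactness, finitely many of the functions $v^2_{0,h}$ embed $\Sigma_2$ in a Euclidean space. The same choices of $h$ give an embedding of $\Sigma_2(f)$ for small $f$. Thus (8) determines $\Phi_f$, and shows that it depends smoothly on $f$ in every finite-dimensional family.

Let $F_1(f,\cdot):\mathbb D\to\Sigma_1(f)$ be the graph parametrization, and put $F_2(f,\cdot)=\Phi_f\circ F_1(f,\cdot)$. On $\partial\mathbb D$ both maps equal $(s,f(s))$. Fix a small $f$. By (8), the derivatives in a direction $h$ have the form

$$\partial_hF_i=v_h\nu_i+dF_i(W^i_h),$$

with the same function $v_h$ for $i=1,2$. Put $X_h=W^2_h-W^1_h$. We show that $X_h=0$.

**Step 2: $X_h$ depends pointwise on $dv_h$.** Let $B$ be a small ball in a finite-dimensional space of boundary values. The 1-forms $\alpha_i=\langle\nu_i,dF_i\rangle$ on $B\times\mathbb D$ are equal, because both vanish on $T\mathbb D$ and take the value $v_h$ on $\partial_h$. By (3) and the symmetry of $\mathrm{II}$,

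$$d\alpha_i(\partial_h,\partial_k)=\langle\nabla_h\nu_i,\partial_kF_i\rangle-\langle\nabla_k\nu_i,\partial_hF_i\rangle=dv_k(W^i_h)-dv_h(W^i_k).$$

Subtracting the two identities gives

$$dv_k(X_h)=dv_h(X_k)\quad\text{for all }h,k.$$

Near any point of $\mathbb D$, Lemma 2 provides $k_1,k_2$ such that $dv_{k_1}$ and $dv_{k_2}$ are independent. Hence $X_h=T(dv_h)$ for a smooth bundle map $T:T^*\mathbb D\to T\mathbb D$ that does not depend on $h$.

Let $\gamma_i=F_i(f,\cdot)^*g_i$, and let $z$ be a global isothermal coordinate for $\gamma_1$. Writing $v=v_h$, we have

$$dz(X_h)=\sigma_1v_z+\sigma_2v_{\bar z},$$

where $\sigma_1,\sigma_2$ are smooth up to the boundary and independent of $h$.

**Step 3: $T=0$.** We have $\gamma_2=\lambda\gamma_1$ for a positive function $\lambda$ depending smoothly on $f$. Also

$$\partial_h\gamma_i=\mathcal L_{W_h^i}\gamma_i+2v\,\mathrm{II}_i,\qquad \mathrm{II}_i=\langle\nabla\nu_i,\cdot\rangle.$$

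Therefore $\mathcal L_{X_h}\gamma_1=2v(\mathrm{II}_1-\lambda^{-1}\mathrm{II}_2)$ modulo multiples of $\gamma_1$. The $d\bar z^2$ component of this identity is

$$\partial_{\bar z}(\sigma_1v_z+\sigma_2v_{\bar z})=c\,v, \tag{9}$$

with a function $c$ independent of $h$. Every Jacobi field occurs as some $v_h$, and $v_{z\bar z}=0$ wherever $v=0$.

At a given point, use Lemma 2 to choose $v$ with $v=0$, $dv=0$ and $v_{\bar z\bar z}\ne0$. Then (9) gives $\sigma_2=0$ at that point, so $\sigma_2\equiv0$. Next choose $v=0$ and $v_z\ne0$ at the point. This gives $\partial_{\bar z}\sigma_1=0$, so $\sigma_1$ is holomorphic.

At a boundary point $s$, choose $h$ with $h(s)=0$ and $h'(s)\ne0$. There $\partial_hF_1=\partial_hF_2=0$, so $X_h=0$, while $v_z\neq0$. Hence $\sigma_1$ vanishes on $\partial\mathbb D$, and so vanishes identically. Thus $X_h=0$ for all $h$ and all small $f$.

**Step 4: the isometry.** At each $(f,z)$, let $L$ be the linear map that equals $d\Phi_f$ on the tangent plane and sends $\nu_1$ to $\nu_2$. Step 3 says that $dF_2=L\,dF_1$ on $B\times\mathbb D$.

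Choose $B$ so that the 1-jets of the corresponding fields $v_h$ span all 1-jets at each point of $\mathbb D$. Then $F_1$ is a submersion, and $F_2$ is locally constant on its fibres. So locally $F_2=\Psi\circ F_1$, with $\Psi$ smooth and $d\Psi=L$.

By (3), the map $(F_1,\nu_1)$ is a submersion into the unit tangent bundle at interior points. So at each such point, $|d\Psi(\nu)|=1$ for an open set of unit vectors $\nu$. A quadratic form is determined by its values on an open cone, so $d\Psi$ is an isometry. By continuity this also holds on $S$, where $\Psi$ is the identity.

Along $\Sigma_1$, these local maps all have the 1-jet given by $\Phi_0$ and $L$. They therefore patch to a matching near $\Sigma_1$. It is injective on the compact set $\Sigma_1$, hence on a neighbourhood of it. ∎

## 4. Proof of Theorem A

### 4.1. Regular curves

Call a curve *regular* for $g$ if its least-area disc is unique and nondegenerate. By (F1) and the implicit function theorem, regular curves form an open set. Near a regular curve, $a_g$ is the local area function of its disc.

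Regular curves are also dense, both among all curves and among those through a given point. By Lemma 1 it suffices to work near a bumpy curve. By (F1), such a curve has finitely many least-area discs, and every least-area disc for a nearby curve is a perturbation of one of them. Their functions $P$ are distinct, because minimal discs with the same boundary and conormal coincide by unique continuation. By (3), their local area functions have distinct differentials, even on the subspace $\{h(s_0)=0\}$. So these functions take pairwise distinct values on a dense set of nearby curves, and those curves are regular.

Let $R_i\subset M_i$ be the union of the least-area discs whose boundaries are regular for both $g_1$ and $g_2$. It has three properties:

- It is open, because each such disc lies in a submersive family.
- It contains $S$, by density among the curves through a point.
- Its closure is $V(g_i)$, because by (F1) a unique least-area disc is a limit of these discs.

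Taking $g_1=g_2$ proves part 1.

For part 3, we have $a_{g'}\ge a_g$, with equality on curves regular for $g$. Density and continuity give equality on all curves.

### 4.2. Gluing

Assume now that $a_{g_1}=a_{g_2}$. Proposition 4 gives a matching $\Psi_\Sigma$ near each disc $\Sigma$ used to define $R_1$.

If $\Sigma\ne\Sigma'$ are two such discs, then every component of $\Sigma\cap\Sigma'$ meets $S$. This is the exchange argument of [MY]. By the local structure of intersections of minimal surfaces, a component missing $S$ would be a finite graph with no isolated points or endpoints, and with only finitely many points of tangency. It would contain a simple closed curve, which bounds subdiscs $D\subset\Sigma$ and $D'\subset\Sigma'$. Say $\operatorname{area}D'\le\operatorname{area}D$. Replacing $D$ by $D'$ gives a Lipschitz disc spanning $\partial\Sigma$, of no greater area, with a crease along an arc. Rounding the crease lowers the area, a contradiction.

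By (U), $\Psi_\Sigma$ and $\Psi_{\Sigma'}$ therefore agree on $\Sigma\cap\Sigma'$. So we may define $\Psi:R_1\to R_2$ by $\Psi|_\Sigma=\Psi_\Sigma|_\Sigma$. Applying (U) along the discs near $\Sigma$ shows that $\Psi=\Psi_\Sigma$ on a neighbourhood of $\Sigma$. Exchanging the two manifolds gives the inverse map. Thus $\Psi:R_1\to R_2$ is a Riemannian isometry fixing $S$.

### 4.3. Extension to the closure

A local isometry on an open set need not extend to the closure of that set. The following estimate shows that ours does.

Let $r(x)=\operatorname{dist}(x,S)$. Fix $\delta>0$, smaller than the injectivity radius of $\widehat M_1$, such that $\{x\in M_1:r(x)\le5\delta\}\subset R_1$. For $\zeta=(x,y,L)\in\mathcal I$ put

$$\Theta_\zeta=\exp_y\circ L\circ\exp_x^{-1}\quad\text{on }\overline B(x,\delta).$$

Fix any Riemannian distance on $\mathcal J$.

**Lemma 5.** *There are $C,\varepsilon_0>0$ such that, for all $x,y\in R_1$ with $r(x)\ge3\delta$ and $\varepsilon:=d(x,y)\le\varepsilon_0$,*

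$$\operatorname{dist}\big(j\Psi(y),\ j\Theta_{j\Psi(x)}(y)\big)\le C\varepsilon^2. \tag{10}$$

*Proof.* Choose discs $\Sigma\ni x$ and $\Sigma'\ni y$ among those defining $R_1$. All constants below are independent of the points and of the discs.

**Step 1: two nearby paths.** We construct Lipschitz paths $c:[0,1]\to\Sigma$ and $\tilde c:[0,1]\to\Sigma'$ in $\{r\ge2\delta\}$, starting at $x$ and $y$, with speeds at most $C$. They will satisfy

$$d(c,\tilde c)\le C\varepsilon^{1/(1+\omega)},\qquad\text{and either } c(1)=\tilde c(1)\text{ or }r(c(1))=3\delta, \tag{11}$$

where $\omega>0$ is a uniform constant.

By (F2), in $\{r\ge2\delta\}$ both discs are locally graphs over their tangent planes, on a uniform scale and with uniform $C^3$ bounds. Fix $\varrho>0$ much smaller than this scale and than $\delta$.

Take a shortest path in $\Sigma$ from $x$ to $\{r=3\delta\}$. Its length is uniformly bounded. Indeed, intrinsic discs of radius $\varrho$ centred on it have area bounded below, while $\operatorname{area}\Sigma\le\operatorname{area}S$. Divide the path by points $x=x_0,\dots,x_N$ into pieces of length at most $\varrho/2$, with $N$ uniformly bounded.

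Suppose the two paths have reached $x_k$ and $y_k\in\Sigma'$, with $k<N$ and $\varepsilon_k=d(x_k,y_k)$ small. Use normal coordinates at $x_k$ in which $T_{x_k}\Sigma$ is horizontal. Locally $\Sigma$ is the graph of a function $u$.

*Case 1: $T_{y_k}\Sigma'$ makes an angle greater than $\pi/4$ with the horizontal.* Consider the height above the graph of $u$, as a function on $\Sigma'$. It is $O(\varepsilon_k)$ at $y_k$, and its gradient is bounded below on a neighbourhood of uniform size. So the two discs meet within intrinsic distance $O(\varepsilon_k)$ of $x_k$ and of $y_k$. Run both paths to that point and stop.

Otherwise, the sheet of $\Sigma'$ through $y_k$ is the graph of a function $\tilde u$ over the horizontal disc $B_{2\varrho}$. The difference $w=\tilde u-u$ solves a homogeneous linear uniformly elliptic equation with uniformly bounded Lipschitz coefficients. Also $|w(0)|\le C\varepsilon_k$ and $|\nabla w|\le C$. Move $y_k$ a distance $O(\varepsilon_k)$ in $\Sigma'$ to the point over $0$. There are two further cases.

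*Case 2: $w$ has no zero in $B_\varrho$.* By Harnack's inequality, $|w|\le C\varepsilon_k$ on $\overline B_{\varrho/2}$. Run both paths over the segment from $0$ to the projection of $x_{k+1}$. This gives $y_{k+1}$ with $\varepsilon_{k+1}\le C\varepsilon_k$, and we continue.

*Case 3: $w$ has a zero in $B_\varrho$.* Let $z$ be a zero nearest to $0$. If $z=0$, stop. Otherwise $w$ has one sign in $B_{|z|}$. Apply Harnack's inequality successively in the balls of radius $2^{-l}|z|$ centred at $(1-2^{-l})z$, for $l\ge0$. Together with $w(z)=0$ and the gradient bound, this gives, for $0<\tau\le1$,

$$|w((1-\tau)z)|\le C\min(\varepsilon_k\tau^{-\omega},\ \tau)\le C\varepsilon_k^{1/(1+\omega)}.$$

Run both paths over the segment from $0$ to $z$ and stop.

The number of steps is uniformly bounded, so $\varepsilon_k\le C\varepsilon$ throughout. The construction is therefore valid for small $\varepsilon_0$, and it proves (11).

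**Step 2: comparison along the paths.** Put $e(\zeta,y)=j\Theta_\zeta(y)$. For $\xi$ tangent at the source point of $\zeta$ and $\tilde\xi$ tangent at $y$, define

$$\mathcal E(\zeta,y)(\xi,\tilde\xi)=de\big(\operatorname{hor}(\zeta,\xi),\tilde\xi\big)-\operatorname{hor}\big(e(\zeta,y),\tilde\xi\big).$$

This is linear in $(\xi,\tilde\xi)$ and smooth in $(\zeta,y)$, and $(\zeta,y)$ ranges over a compact set. Its definition does not involve $\Psi$.

Let $x'\in R_1\setminus S$. Local isometries commute with exponential maps, so $e(j\Psi(x''),y)=j\Psi(y)$ for all $(x'',y)$ near $(x',x')$. Differentiating this and using (7) shows that $\mathcal E(j\Psi(x'),y)=0$ for $y$ near $x'$. We have no lower bound for the size of that neighbourhood. However, all $y$-derivatives vanish at $y=x'$, so Taylor's theorem gives, for every $l$,

$$|\mathcal E(j\Psi(x'),y)|\le C_l\,d(x',y)^l\qquad\text{whenever }d(x',y)\le\delta, \tag{12}$$

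with $C_l$ independent of $x'$. Choose $l\ge2(1+\omega)$.

By (7), the path $j\Psi(\tilde c)$ solves the ordinary differential equation $\dot\zeta=\operatorname{hor}(\zeta,\dot{\tilde c})$. By (11) and (12), the path $e(j\Psi(c),\tilde c)$ solves the same equation up to an error $O(\varepsilon^2)$. Both paths stay in a fixed compact subset of $\mathcal J$.

The two paths agree at time 1. This is clear if $c(1)=\tilde c(1)$. If $r(c(1))=3\delta$, then $B(c(1),\delta)\subset R_1$, so $\Psi=\Theta_{j\Psi(c(1))}$ on that ball. Gronwall's inequality, run backwards to time 0, gives (10). ∎

By Lemma 5 and compactness of the collar $\{r\le5\delta\}$, the map $j\Psi$ is uniformly continuous on $R_1$. So it extends continuously to $V(g_1)$, with values in $\mathcal I$. The same holds for $\Psi^{-1}$ on $V(g_2)$. By density, the extensions of $\Psi$ and $\Psi^{-1}$ are mutually inverse homeomorphisms.

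Estimate (10) passes to the limit for $x,y\in V(g_1)$ with $r(x)>3\delta$. Hence the extended map is $C^1$ on the interior of $V(g_1)$, with isometric differential. By the Myers–Steenrod theorem it is a smooth local isometry there. In particular, it maps the interior of $V(g_1)$ into that of $V(g_2)$. By symmetry this proves part 2.

Finally, suppose $V(g_1)=M_1$. Then $\Psi(M_1)$ is open and compact, so it is all of $M_2$. If instead the shadow is nonempty, take $g'=(1+\chi)g_1$ with $\chi\ge0$ smooth, nonzero and supported in the shadow. This metric is admissible, and by part 3 it has the same least areas. It has larger volume, so it is not isometric to $g_1$. ∎

## 5. Proofs of Theorem B and Corollary C

The next lemma carries matchings across degenerate discs.

**Lemma 6.** *Let $F:B\times\mathbb D\to M_1$ be a smooth family of discs and a submersion. If every disc of the family is a smooth limit of matched discs, then every disc of the family is matched.*

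*Proof.* For any smooth family of discs $G:B\times\mathbb D\to M_1$, define $\zeta_G(b,z)\in\mathcal J$ as follows. Let $c$ be the image under $G(b,\cdot)$ of the segment from $1\in\partial\mathbb D$ to $z$. Solve $\dot\zeta=\operatorname{hor}(\zeta,\dot c)$ starting from $\iota_{G(b,1)}$, and take the endpoint. The solution exists because $\widehat M_2$ is closed and the norm of $L$ is conserved. The map $\zeta_G$ is smooth, and it depends continuously on $G$ in the $C^\infty$ topology.

Suppose $G(b_0,\mathbb D)$ is matched by $\Psi$. Then (7) gives $\zeta_G=j\Psi\circ G$ near $\{b_0\}\times\mathbb D$. So the following hold at the points of $\{b_0\}\times\mathbb D$:

1. $d\zeta_G=\operatorname{hor}(\zeta_G,dG)$, in all directions tangent to $B\times\mathbb D$.
2. $\zeta_G\in\mathcal I$, and its target point lies in $M_2$.
3. $\zeta_G=\iota_G$ at boundary points.

Given $b_0$, choose matched discs converging to $F(b_0,\mathbb D)$. They can be written as $\varphi_k(F(b_0,\mathbb D))$, where $\varphi_k$ are diffeomorphisms of $M_1$ converging smoothly to the identity. Apply the above to $G=\varphi_k\circ F$ and pass to the limit. It follows that properties 1–3 hold for $F$ everywhere.

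By property 1, $\zeta_F$ is locally constant on the fibres of $F$. So locally it equals $(x,\Psi(x),L(x))$ at $x=F(b,z)$, with $\Psi$ and $L$ smooth and $d\Psi=L$. By properties 2 and 3, $\Psi$ is a matching. Along each disc, these local matchings have the 1-jet prescribed by $\zeta_F$, so they patch together. ∎

### Proof of Theorem B

**Step 1: every minimal disc of $M_1$ is matched.** Let $\Sigma\subset M_1$ be a nondegenerate minimal disc. Let $a$ be its local area function, on an arbitrarily small open set $U$ of curves. Countably many local families cover the nondegenerate minimal discs of $M_2$. Let $a_k:U_k\to\mathbb R$ be their area functions.

If $\Gamma\in U$ is bumpy for $g_2$, the hypothesis gives $a(\Gamma)=a_k(\Gamma)$ for some $k$. By Lemma 1 and Baire's theorem, one of the sets $\{a=a_k\}$ is somewhere dense. It is relatively closed in $U\cap U_k$, so it has interior points. By Proposition 4, the corresponding discs near $\Sigma$ are matched.

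Together with Lemma 3, this shows that matched discs are dense among all minimal discs of $M_1$. Each minimal disc lies in a submersive family of minimal discs, so by Lemma 6 it is matched.

It remains to glue the matchings. The exchange argument does not apply to unstable discs, so we use homology instead.

**Step 2: the space of germs.** Let $\mathcal G$ be the space of germs of matchings, with the sheaf topology. The source and target maps $\pi_i:\mathcal G\to M_i$ are local homeomorphisms. Since a germ is determined by its 1-jet, $\mathcal G$ is Hausdorff. It is thus a 3-manifold with boundary.

Every point of $S$ lies on a minimal disc, by (F1). By Step 1 and (U), exactly one germ lies over it. So $\partial\mathcal G$ is a copy of $S$. Let $\mathcal G_0$ be the component of $\mathcal G$ containing it.

By Step 1 and (U), each minimal disc of $M_1$ has a canonical lift to $\mathcal G_0$. The lift varies continuously with the disc, because a matching near one disc also matches all nearby discs.

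**Step 3: $S$ bounds in $\mathcal G_0$.** Choose poles $p_0,p_1\in S$, and half-ball neighbourhoods $U_0,U_1$ of them on which matchings are defined. Any minimal disc whose boundary is a sufficiently short curve near $p_l$ lies in $U_l$. Otherwise it would contain a point at a definite distance from its boundary, and the monotonicity formula would contradict the area bound in (F3).

Take a smooth path of curves $\Gamma_t$, $0\le t\le1$, close to the family of latitude circles. By Lemma 1 we may take $\Gamma_0$ and $\Gamma_1$ to be short curves around $p_0$ and $p_1$ that are bumpy for $g_1$. By (F3), the set

$$\mathcal W=\{(t,\Sigma):\ \Sigma\subset M_1\text{ a minimal disc},\ \partial\Sigma=\Gamma_t\}$$

is compact.

By this compactness and (1), the path lies in a finite-dimensional family of paths, with the same endpoints, that is transverse to $\Pi$. By Sard's theorem, after a small perturbation within this family, $\mathcal W$ is a compact 1-manifold whose boundary consists of the discs over $t=0$ and $t=1$. The number of discs over $t=0$ is odd, by (F3). So some arc of $\mathcal W$ joins $t=0$ to $t=1$.

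Parametrize the discs along this arc and lift them. We obtain a continuous map $[0,1]\times\mathbb D\to\mathcal G_0$. As a chain modulo 2, its boundary consists of the two end discs and an annulus mapped into $S$.

Let $C_l\subset S\cap U_l$ be the small cap bounded by $\Gamma_l$. Each end disc together with its cap is a cycle in the lift of $U_l$, which is contractible. Hence the cycle formed by the annulus, $C_0$ and $C_1$ bounds in $\mathcal G_0$.

This cycle has degree one modulo 2 on $S$. Indeed, the function $t$ along the arc is homotopic, with fixed endpoints, to the identity of $[0,1]$, and the latitude circles sweep once across $S$. Therefore

$$[S]=0\quad\text{in }H_2(\mathcal G_0;\mathbb Z_2).$$

**Step 4: conclusion.** If $\mathcal G_0$ were noncompact, duality would give

$$H_3(\mathcal G_0,S;\mathbb Z_2)\cong H^0_c(\mathcal G_0;\mathbb Z_2)=0.$$

Then $H_2(S;\mathbb Z_2)\to H_2(\mathcal G_0;\mathbb Z_2)$ would be injective, contradicting Step 3. So $\mathcal G_0$ is compact.

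Each $\pi_i:\mathcal G_0\to M_i$ is therefore a covering map. It has one sheet over $S$, so it is a homeomorphism. The map $\pi_2\circ\pi_1^{-1}$ is locally a matching, and it is the required isometry. ∎

### Proof of Corollary C

Let $\Sigma$ be a minimal disc with boundary $\partial\Sigma_t$. If $\tau|_\Sigma$ had a maximum or minimum different from $t$, then $\Sigma$ would touch another leaf from one side at an interior point. It would then equal that leaf, which is impossible. So $\Sigma_t$ is the unique least-area disc for its boundary. It is nondegenerate, because it carries the Jacobi field $1/|\nabla\tau|$, which is positive up to the boundary.

Thus all curves near $\partial\Sigma_t$ are regular for $g_1$. By §4.1, a dense set of them is also regular for $g_2$, and Proposition 4 matches their discs. By Lemma 6, every leaf $\Sigma_t$ is matched. By (U), these matchings define a single matching on $M_1$ minus the two poles.

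Near a pole, and off the normal geodesic issuing from it, this matching agrees with the smooth map that identifies boundary normal coordinates in $M_1$ and $M_2$. So it extends across the pole as a matching. The resulting map $M_1\to M_2$ is a covering with one sheet over $S$, hence an isometry. ∎

**Scope.** The results concern discs and smooth metrics in dimension three. I do not prove Theorem A for minimizers of arbitrary genus, since §4.2 uses the topology of the disc. I also do not know whether Theorem B remains true in the presence of closed minimal surfaces.
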